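\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,bm,mathrsfs}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\co}{\mathcal O}
\newcommand{\NN}{\mathscr N}
\newcommand{\HH}{\mathcal H}
\newcommand{\WW}{\mathcal W}
\newcommand{\red}{\mathrm{red}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\GL}{\mathrm{GL}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{BigThm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
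\renewcommand{\theBigThm}{\Alph{BigThm}}

\begin{document}

\title{On the supersingular locus of the $\GU(r,s)$ Shimura variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every signature $(r,s)$ we describe a smooth dense open subscheme of each irreducible
component of the supersingular locus of a $\GU(r,s)$ Shimura variety at an odd inert prime.
We also prove that this locus is singular exactly where two of its local branches meet.
The second result holds for the Siegel moduli space as well.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the geometry of the basic locus in the special fiber of a Shimura
variety. For a unitary group of signature $(r,s)$ at an inert prime this is the supersingular
locus. Vollaard \cite{Vol} and Vollaard--Wedhorn \cite{VW} described it in signature $(n-1,1)$,
and Howard--Pappas \cite{HP} in signature $(2,2)$. In these cases every irreducible component is
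a smooth projective Deligne--Lusztig variety. Howard and Pappas relied on an exceptional
isomorphism, and left open what the answer should look like in general.

Signature $(n-2,2)$ has since been treated by Fox--Imai \cite{FI}, after passing to the
perfection, and by Fox--Howard--Imai \cite{FHI}, who find in each component a smooth open subscheme
fibered over a Deligne--Lusztig variety. In arbitrary signature the \emph{set} of components is
understood. Xiao--Zhu \cite{XZ} parametrized it when $rs$ is even, and the general case is
covered by Zhou--Zhu \cite{ZZ}, Nie \cite{Nie} and He--Zhou--Zhu \cite{HZZ}. These works study
perfect schemes, and so do not detect whether the supersingular locus is smooth at a given point.

We obtain smooth open subschemes fibered over Deligne--Lusztig varieties in every signature, and
show that the generic fibers are rational up to a purely inseparable map. We also locate the
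singularities of the whole supersingular locus. Both results rest on Theorem \ref{thm:smooth}, a
smoothness statement for reduced subschemes of a basic Rapoport--Zink space of Hodge type.
It is proved by solving Lang's equation, with a convergent product, over a coordinate subspace of
the deformation space.

Several ingredients come from earlier work. When $rs$ is even, the perfections of our open
subschemes are instances of the construction of \cite{XZ}. Cutting an affine Deligne--Lusztig
variety along the orbits of a unipotent group is the method of \cite{GHKR} and \cite{HV}; related
stratifications appear in \cite{CV}. Oort \cite{Oort} used coordinate subspaces of the universal
display to prove that Newton strata are smooth at points of $a$-number one.

Our description is less complete than the one in \cite{HP}. We do not determine the boundary
of the open part of a component, or the intersection of two components, and we identify the
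fibers only after perfection.

\subsection{The local result}

Let $k$ be an algebraically closed field of characteristic $p>2$, let $W=W(k)$, and let $E/\Q_p$
be the unramified quadratic extension. Fix $r,s\ge 1$ with $n=r+s\ge 3$, and a supersingular
principally polarized $p$-divisible group $\bm X$ over $k$ with a compatible $\co_E$-action of
signature $(r,s)$. Let $\NN$ be the associated Rapoport--Zink space, in which the quasi-isogenies
to $\bm X$ respect the polarizations exactly. Attached to $\bm X$ is a Hermitian
$E$-space $\bm V$ of dimension $n$. A \emph{vertex lattice} is an $\co_E$-lattice
$\Lambda\subset \bm V$ with $p\Lambda\subset\Lambda^\vee\subset\Lambda$, and its \emph{type} is
the length of $\Lambda/\Lambda^\vee$.

The components are indexed by a set $\WW$ of palindromes in the letters $0$ and $1$.
\begin{itemize}
\item If $rs$ is even, $\WW$ consists of the palindromes of length $n$ with $r$ ones.
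Set $t(w)=0$ or $n$, according as the middle letter of $w$ is $0$ or $1$.
\item If $rs$ is odd, $\WW$ consists of the palindromes of length $n-1$ whose middle letter differs
from its two neighbors, and which have $r-1$ ones away from the middle.
Set $t(w)=1$ or $n-1$, according as the middle letter is $0$ or $1$.
\end{itemize}
In both cases $\WW$ has $\binom{\lfloor r/2\rfloor+\lfloor s/2\rfloor}{\lfloor s/2\rfloor}$ elements.

Cut $w\in\WW$ into maximal runs of equal letters. There is an odd number $\ell$ of runs; call
their lengths $b_1,\dots,b_\ell$. Let $\Omega$ be a nondegenerate Hermitian space over $\F_{p^2}$
whose dimension is the length of $w$, and extend its form to $\Omega_k$, linearly in the first
variable and Frobenius-linearly in the second. Let $Y_w$ be the variety of flags
\[
0=G_0\subset G_1\subset\cdots\subset G_\ell=\Omega_k,\qquad \dim (G_c/G_{c-1})=b_c,
\]
such that $G_{\ell-c}=G_c^\perp$ whenever the $c$-th run consists of ones. It is a smooth,
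projective and irreducible Deligne--Lusztig variety of dimension $\frac12\sum_c b_cb_{c+1}$. Set
\[
e(w)=\Big\lfloor \frac{rs}{2}\Big\rfloor-\frac12\sum_{c=1}^{\ell-1}b_cb_{c+1}.
\]

\begin{BigThm}\label{thm:A}
The irreducible components of $\NN_\red$ are in bijection with the pairs $(\Lambda,w)$, where
$w\in\WW$ and $\Lambda$ is a vertex lattice of type $t(w)$. The component $\NN_{\Lambda,w}$ has a
dense open subscheme $\NN^\circ_{\Lambda,w}$, given by the lattice conditions of
Definition \ref{def:open}, with the following properties.
\begin{enumerate}
\item It is a smooth $k$-scheme of dimension $\lfloor rs/2\rfloor$.
\item It admits a flat surjective morphism to $Y_w$.
\item Its perfection is birational, over $Y_w^\perf$, to the perfection of $Y_w\times\A^{e(w)}$.
\end{enumerate}
\end{BigThm}

The second theorem concerns all points of $\NN_\red$, and is not special to unitary groups.

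\begin{BigThm}\label{thm:B}
Let $\NN$ be one of the following:
\begin{enumerate}
\item the unitary Rapoport--Zink space above;
\item the Rapoport--Zink space of a principally polarized supersingular $p$-divisible group;
\item a basic Rapoport--Zink space of Hodge type with hyperspecial level, whose
$p$-divisible group is connected and whose group $J$ of self-quasi-isogenies is quasi-split.
\end{enumerate}
One can choose a smooth dense open subscheme in each irreducible component of $\NN_\red$ so that
every point of $\NN_\red$ lies in exactly one of the chosen subschemes.
In particular, every point is a smooth point of some component, and $\NN_\red$ is singular
precisely at the points lying on more than one component.
\end{BigThm}

\subsection{The global result}

Let $S$ be the special fiber over $k$ of a $\GU(r,s)$ Shimura variety attached to a quadratic
imaginary field in which $p$ is inert, or of the moduli space of principally polarized abelian
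varieties of dimension $g$. The level is hyperspecial at $p$ and sufficiently small away from $p$.
Let $S^{\mathrm{ss}}$ be the reduced supersingular locus. A \emph{branch} at a closed point is an
irreducible component of the spectrum of the completed local ring, with its reduced structure.

\begin{BigThm}\label{thm:C}
At every closed point of $S^{\mathrm{ss}}$ there is a formally smooth branch. Hence
$S^{\mathrm{ss}}$ is smooth at a point if and only if it has only one branch there.
In the unitary case each irreducible component of $S^{\mathrm{ss}}$ is isomorphic to one of the
schemes $\NN_{\Lambda,w}$ of Theorem \ref{thm:A}.
\end{BigThm}

\subsection{Notation}

We write $W_\Q=W[1/p]$, and $\sigma$ for the Frobenius of any ring of Witt vectors. Dieudonn\'e
modules are covariant. Locally closed subsets of a scheme carry their reduced structure, and
$X^\perf$ is the perfection of $X$. If $\HH$ is a smooth affine group scheme over $W$, we regard
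$\HH(W)$ as a perfect proalgebraic group over $k$, acting on the Witt vector affine Grassmannian
of \cite{Zhu}. Descriptions of $k$-points are meant to hold over every algebraically closed
extension of $k$.

\section{Lattices and smooth strata}\label{s:strata}

In this section we construct smooth subschemes of a basic Rapoport--Zink space of Hodge type,
and use them to partition its reduced scheme.

\subsection{The Rapoport--Zink space}\label{ss:RZ}

Fix an unramified local Shimura datum of Hodge type. It provides a $p$-divisible group $\bm X$
over $k$, with Dieudonn\'e module $\bm M$ and isocrystal $N$, and a reductive group
$G\subset\GL(\bm M)$. The automorphism
\[
\theta(g)=FgF^{-1}
\]
preserves $G(W_\Q)$. We assume that $\bm X$ is connected and that the datum is basic. Then $\theta$
is the Frobenius of a $\Q_p$-form $J$ of $G_{W_\Q}$.

The Rapoport--Zink space $\NN$ is a closed formal subscheme of the space of all $p$-divisible groups
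with a quasi-isogeny to $\bm X$. It is formally smooth over $W$, say of relative dimension $d_0$.
We use two facts about it, for which see \cite{Kim,HP2} and \cite[\S 3.2]{Zhu}. The second is
Faltings' description \cite{Fal} of the deformation ring, in the language of displays \cite{Zink}.

\begin{itemize}
\item[(RZ1)] The set $\NN(k)$ consists of the lattices $M\subset N$ for which the pair $(VM,M)$ is
$G(W_\Q)$-conjugate to $(V\bm M,\bm M)$. This identifies $\NN_\red^\perf$ with a closed subscheme of
the affine Grassmannian.

\item[(RZ2)] Let $M\in\NN(k)$ and let $G_M\subset \GL(M)$ be the corresponding reductive group. Let
$\mu$ be a cocharacter of a maximal torus of $G_M$ with $VM=\mu(p)M$, and let
$u_\alpha:\mathbb G_a\to G_M$ be the root homomorphisms. The completed local ring of $\NN\otimes k$
at $M$ is
\[
R_M=k[[\,t_\alpha:\langle\alpha,\mu\rangle=1\,]].
\]
The display of the universal $p$-divisible group is obtained from the constant display
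$M\otimes W(R_M)$ by composing $F$ and the divided Frobenius $F_1$ with
$\prod_\alpha u_\alpha([t_\alpha])$.
\end{itemize}

\subsection{The strata}

Let $x$ be a point of the Bruhat--Tits building of $J$ over $\Q_p$, and let $\mathcal K$ be its
parahoric group scheme over $\Z_p$. For a cocharacter $\xi$ of $J$ defined over $\Q_p$, let
$U_\xi\subset J$ be the unipotent group on whose Lie algebra $\xi$ has positive weights.

\begin{definition}
Let $D\in \NN(k)$, and let $T$ be a maximal torus of $G_{W_\Q}$ whose apartment contains $x$ and the
points defined by $D$ and $VD$. A group scheme $\HH$ is \emph{adapted to $D$} if, for some such $x$
and $T$, it is either $\mathcal K$ or the closure in $\mathcal K$ of a group $U_\xi$ with $\xi$
factoring through $T$. Writing $H=\HH(W)$, we set
\[
Z(H,D)=\{M\in\NN(k):(VM,M)\in H\cdot(VD,D)\}.
\]
\end{definition}

Every parahoric $\mathcal K$ is adapted to every $D$, because $D$ and $VD$ lie in the closure of one
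facet, and two facets lie in a common apartment.

By \cite{BT} an adapted $\HH$ is smooth and affine with connected fibers. The automorphism $\theta$ of $H$
is induced by $\sigma$. Write $VD=\mu(p)D$ with $\mu\in X_*(T)$, and normalize the $u_\alpha$ using
$G_D$. There are $c_\alpha\in\Z\cup\{\infty\}$ with
\[
H\cap u_\alpha(W_\Q)=u_\alpha(p^{c_\alpha}W),
\]
and $t\mapsto u_\alpha(p^{c_\alpha}t)$ defines a morphism $\mathbb G_a\to\HH_W$ when $c_\alpha$ is finite. Set
\[
\Sigma=\{\alpha:\langle\alpha,\mu\rangle=1\text{ and }c_\alpha\le 0\}.
\]

\begin{lemma}\label{lem:lang}
Let $P\subset H$ be a closed subgroup containing a congruence subgroup, and put
\[
X(P)=\{gP\in H/P: g^{-1}\theta(g)\in P\,\theta(P)\}.
\]
This is a locally closed normal perfect subscheme of $H/P$, of pure dimension
$\dim P/(P\cap\theta^{-1}P)$. Every point of it has a representative with $g^{-1}\theta(g)\in P$.
If $P$ is connected, then $H^\theta$ permutes the components of $X(P)$ transitively.
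\end{lemma}

\begin{proof}
Dividing by a $\theta$-stable congruence subgroup, we may assume that $H$ is finite dimensional; by
Lang's theorem the $\theta$-fixed points of the quotient lift.
The set $P\theta(P)$ is an orbit of $P\times\theta(P)$, so it is the perfection of a smooth locally closed
variety. The inverse image of $X(P)$ in $H$ is the inverse image of this orbit under the Lang map
$g\mapsto g^{-1}\theta(g)$, which is a finite \'etale Galois cover with group $H^\theta$. This gives the
first and last claims. If $g^{-1}\theta(g)=b\,\theta(c)$ with $b,c\in P$, then the Lang map sends $gc^{-1}$ to
$cb\in P$.
\end{proof}

Take for $P$ the stabilizer of $D$ in $H$. Then $\theta(P)$ is the stabilizer of $FD$, and
$\theta^{-1}(P)$ that of $VD$. Applying $F$ shows that $M\in Z(H,D)$ if and only if
$(M,FM)\in H\cdot(D,FD)$. Since $F(gD)=\theta(g)FD$, the map $gP\mapsto gD$ identifies $X(P)$ with
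$Z(H,D)^\perf$.

The group $P$ meets the root group of $\alpha$ in level $\max(c_\alpha,0)$, and
$P\cap\theta^{-1}P$ meets it in level $\max(c_\alpha,0,\langle\alpha,\mu\rangle)$. The two groups have
the same intersection with $T$. Hence $Z(H,D)$ is locally closed in $\NN_\red$, of pure
dimension $\#\Sigma$.

\subsection{Smoothness}

A scheme with normal perfection can still have cusps. We now show that $Z(H,D)$ has none.

\begin{theorem}\label{thm:smooth}
If $\HH$ is adapted to $D$, the reduced $k$-scheme $Z=Z(H,D)$ is smooth of pure dimension $\#\Sigma$.
\end{theorem}

\begin{proof}
Let $M\in Z(k)$, and write $(VM,M)=h(VD,D)$ with $h\in H$. Conjugating $T$, $\mu$ and the $u_\alpha$ by
$h$ gives data at $M$ as in (RZ2), with the same $c_\alpha$. Consider the quotient
\[
R=k[[\,t_\alpha:\alpha\in\Sigma\,]]
\]
of $R_M$, with maximal ideal $\mathfrak m$, and let $X$ be the universal $p$-divisible group over $R$.
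Its display has Frobenius $uF$, where
\[
u=\prod_{\alpha\in\Sigma}u_\alpha([t_\alpha]).
\]
By the definition of $\Sigma$, the element $u$ lies both in $G_M(W(R))$ and in $\HH(W(R))$.

The Frobenius of $W(R)$ induces an endomorphism $\theta$ of $\HH(W(R))$ satisfying $Fg=\theta(g)F$. As
$u$ is trivial modulo $\mathfrak m$, the element $\theta^i(u)$ is trivial in $\HH(W(R/\mathfrak m^{p^i}))$.
We may therefore define $g\in\HH(W(R))$ by the convergent product
\[
g^{-1}=u\,\theta(u)\,\theta^2(u)\cdots.
\]
It is trivial modulo $\mathfrak m$ and satisfies $g^{-1}\theta(g)=u$, that is,
\begin{equation}\label{eq:intertwine}
g\circ(uF)=F\circ g
\end{equation}
on $N\otimes_W W(R)$.

For large $i$ the maps $p^ig$ and $p^ig^{-1}$ send $M\otimes W(R)$ into $pM\otimes W(R)$, and so respect
the Hodge filtrations. They intertwine the Frobenius operators by (\ref{eq:intertwine}). They also
intertwine the divided Frobenius operators, since $pF_1=F$ and $W(R)$ has no $p$-torsion. Thus they
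are morphisms between the display of $X$ and the constant display. Applying \cite{Zink} over each
$R/\mathfrak m^j$ and passing to the limit, we obtain a quasi-isogeny from $X$ to $\bm X_R$ over
$\Spec(R)$, extending the given one at the closed point.

This is a morphism from the scheme $\Spec(R)$ to the Rapoport--Zink space of $\bm X$. By rigidity of
quasi-isogenies, it induces the quotient map $R_M\to R$ on completions. The display of a $p$-divisible
group is compatible with base change \cite{Lau}, so a geometric point of $\Spec(R)$ is sent to the
lattice $gM$, where $g$ now denotes the specialization. As $uM=M$, we have
\[
(gM,FgM)=(gM,guFM)=gu\cdot(M,FM).
\]
Hence every geometric point lands in $Z$. Since $R$ is reduced, the morphism factors through $Z$, and we
obtain a surjection $\widehat{\co}_{Z,M}\to R$.

By Lemma \ref{lem:lang} the scheme $Z^\perf$ is normal, so $Z$ is geometrically unibranch. It is also
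reduced and excellent, and so $\widehat\co_{Z,M}$ is a domain. Its dimension is $\#\Sigma=\dim R$, and
the surjection is an isomorphism.
\end{proof}

\subsection{A partition of the reduced scheme}\label{ss:partition}

Choose $\xi$ so that $U=U_\xi$ is the unipotent radical of a minimal parabolic subgroup of $J$, and let
$C$ be the centralizer of $\xi$. The weight spaces of $\xi$ give a grading $N=\bigoplus N^i$ by
subisocrystals. For a lattice $M\subset N$ put
\[
\gr M=\bigoplus_i\,(M\cap N^{\ge i})/(M\cap N^{>i})\subset N.
\]
This operation commutes with $V$, and $\gr(uM)=\gr M$ for $u\in U(W_\Q)$.

Let $M\in\NN(k)$. By the Iwasawa decomposition, some element of $U(W_\Q)$ carries the pair $(VM,M)$
into the apartment of a maximal torus of $C$. Lattices in such an apartment are graded. Hence
\begin{equation}\label{eq:iwasawa}
(VM,M)\in U(W_\Q)\cdot(VD,D),\qquad D=\gr M,
\end{equation}
and $D\in\NN(k)$ by (RZ1). We call such a $D$ a \emph{graded point}. Let $\delta(D)$ be the number
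of roots $\alpha$ of $C$ with $\langle\alpha,\mu\rangle=1$, where $\mu$ is a cocharacter of $C$ with
$VD=\mu(p)D$.

\begin{proposition}\label{prop:partition}
Suppose that every graded point over an algebraically closed extension of $k$ is defined over $k$, and
that $\delta=\delta(D)$ is independent of $D$. Then $\NN_\red$ has pure dimension $d=(d_0-\delta)/2$, and the
conclusion of Theorem \ref{thm:B} holds.
\end{proposition}

\begin{proof}
Choose $x$ in the building of $C$, let $H_0=U(W_\Q)\cap\mathcal K(W)$, and put
$H_j=\xi(p)^{-j}H_0\,\xi(p)^j$. These groups increase with $j$ and exhaust $U(W_\Q)$. Two facets of the
building of $C$ lie in a common apartment, so each $H_j$ is adapted to each graded point $D$.

Fix $D$, and take $j$ so large that $c_\alpha\le-1$ for all roots $\alpha$ of $U$. Then $H_j$ contains the
stabilizer $P$ of $D$ in $U(W_\Q)$. Let $d_\pm$ be the number of roots of $U$ with
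$\langle\alpha,\mu\rangle=\pm1$. The group $P\cap\theta^{-1}P$ has codimension $d_+$ in $P$ and
codimension $d_-$ in $\theta^{-1}P$. As $P$ and $\theta^{-1}P$ have the same codimension in $H_j$, we find
$d_+=d_-$. Also $d_0=d_++d_-+\delta$. Theorem \ref{thm:smooth} now shows that $Z(H_j,D)$ is smooth of pure
dimension $d$.

By (\ref{eq:iwasawa}) and the inclusion $P\subset H_j$ we have $Z(H_j,D)=\NN(k)\cap H_jD$. Thus $Z(H_j,D)$ is
closed in $Z(H_{j+1},D)$. Both are smooth of the same pure dimension, so the first is a union of connected
components of the second. Call a connected component of some $Z(H_j,D)$, with $j$ large, a \emph{piece}. By
(\ref{eq:iwasawa}) and the first hypothesis, every geometric point of $\NN_\red$ lies in exactly one piece.

The generic point of an irreducible component lies in a piece, whose closure is then that component. So
all components have dimension $d$, and conversely every piece is dense and open in a component. This proves
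the first claim of Theorem \ref{thm:B}. If a point lies on only one component, it belongs to the piece of
that component, and $\NN_\red$ is smooth there. A point lying on two components is singular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
In case (3) the group $C$ is a torus. The graded points lie in its apartment, so they are defined over $k$, and
$\delta=0$.

In case (2), let $2g$ be the height. Each nonzero $N^i$ has rank $2$ and slope $1/2$. The Dieudonn\'e lattices
in such an isocrystal are the $F^j$-translates of any one of them, so the graded points are defined over $k$. The
group $C$ has $\lceil g/2\rceil$ simple factors, all of type $A_1$, and $\mu$ is noncentral on each. Thus
$\delta=\lceil g/2\rceil$. This gives $d=\lfloor g^2/4\rfloor$, in agreement with \cite{LO}.

In case (1) the hypotheses of Proposition \ref{prop:partition} are checked in Lemma \ref{lem:graded} below.
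\end{proof}

\section{Deligne--Lusztig varieties and the irreducible components}\label{s:DL}

From now on $\NN$ is the unitary Rapoport--Zink space of the introduction.

\subsection{Hermitian lattices}

We recall the linear algebra of \cite[\S 1]{Vol}. The action of $\co_E$ splits the isocrystal as
$N=N_0\oplus N_1$. The summands are interchanged by $F$, and are dual under the polarization form
$\langle\cdot,\cdot\rangle$. We number them so that $M_0/VM_1$ has dimension $r$ for $M\in\NN(k)$. The
operator $\tau=FV^{-1}$ has slope $0$, and $\bm V=N_0^\tau$. Choose $\eta\in\co_E^\times$ with
$\eta^\sigma=-\eta$, and put
\[
\{y,y'\}=\eta p^{-1}\langle y,Fy'\rangle,\qquad y,y'\in N_0.
\]
This form is Hermitian on $\bm V$. For a lattice $L\subset N_0$ let $L^\vee=\{y:\{y,L\}\subset W\}$, so that
$L^{\vee\vee}=\tau L$. If $M\in\NN(k)$ and $L=M_0$, then $L^\vee=FM_1$, and $M\mapsto L$ is a bijection
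\[
\NN(k)\cong\{L\subset N_0: pL\subset L^\vee\subset L,\ \dim_k(L/L^\vee)=r\}.
\]
In particular the discriminant of $\bm V$ has valuation congruent to $r$ modulo $2$. The anisotropic kernel
of $\bm V$ therefore has dimension $0$ if $r$ and $s$ are even, $1$ if $n$ is odd, and $2$ if $r$ and $s$ are odd.

Identify $\GL(N_0)$ with the group of $\co_E$-linear isometries of $N$. Then $\theta(g)=(g^\dagger)^{-1}$, where
$\{g^\dagger y,y'\}=\{y,gy'\}$, and $(gL)^\vee=\theta(g)L^\vee$. The fixed group of $\theta$ is $\mathrm U(\bm V)$.

The space $\NN$ is open and closed in the Rapoport--Zink space for the group of unitary similitudes, and
$d_0=rs$. A similitude with factor in $W^\times$ is the product of an isometry and a scalar in $W^\times$, and such
scalars fix all lattices. So Section \ref{s:strata} applies to $\NN$ and to subgroups of $\GL(N_0)$.

\subsection{Standard points}

Let $w=w_1\cdots w_{n'}\in\WW$, where $n'$ is $n$ or $n-1$. Let $I=\{1,\dots,n'\}$, with the involution
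$i'=n'+1-i$. If $i$ lies in the $c$-th run of $w$, set
\[
z_i=\frac{c}{2}-\frac{\ell+1}{4}\in\tfrac12\Z.
\]
When $rs$ is odd we add to $I$ one more index $*$, with $*'=*$ and $z_*=0$, and let $w_*$ be the letter opposite
to the middle letter of $w$. In all cases $\#I=n$, $\sum w_i=r$, $w_{i'}=w_i$ and $z_{i'}=-z_i$.

A \emph{$w$-basis} of $\bm V$ is a basis $(e_i)_{i\in I}$ with $\{e_i,e_{i'}\}=p^{-w_i}$ and $\{e_i,e_j\}=0$ for
$j\neq i'$. Such bases exist, since $\bm V$ is determined by its dimension and the parity of its discriminant.
The lattice $D=\bigoplus We_i$ has dual $D^\vee=\bigoplus p^{w_i}We_i$, so it is a point of $\NN(k)$.

\begin{lemma}\label{lem:graded}
Every graded point of $\NN$ is spanned by a $w$-basis, for some $w\in\WW$. The basis can be chosen so that $U$ contains the
root group of the matrix entry $(i,j)$ whenever $z_i<z_j$. Moreover $\delta=0$ if $rs$ is even, and $\delta=1$ if
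$rs$ is odd.
\end{lemma}

\begin{proof}
We may take $\xi$ in $\mathrm U(\bm V)$. Its nonzero weight spaces in $\bm V$ are isotropic lines, dual in pairs, and its zero
weight space $\bm V^0$ is anisotropic. A graded point is a sum of lattices in the scalar extensions of these lines and a lattice
$L^0$ in that of $\bm V^0$. On each pair of lines we can choose generators in $\bm V$ whose product is $1$ or $p^{-1}$.
If $\bm V^0$ is a line we can do the same, as every unit of $\Z_p$ is a norm from $E$.

Suppose $\dim \bm V^0=2$. The length of $L^0/L^{0\vee}$ is odd, hence equal to $1$. Duality is an automorphism of the
tree of lattice classes, and it moves the class of $L^0$ to a neighbor. If $\tau L^0\ne L^0$, the successive duals of $L^0$
trace a path without backtracking. This is impossible, because the lattices $\tau^jL^0$ form a bounded set. So $L^0$ comes from
a vertex lattice of type $1$ in $\bm V^0$, which has an orthogonal basis with norms $1$ and $p^{-1}$.

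Number the generators by decreasing weight of $\xi$. In the last case, of the two generators of $L^0$ put in the middle the one
whose letter differs from that of its neighbors, and call the other $e_*$. This is a $w$-basis with the stated property. The only
roots of $C$ are the two belonging to $\bm V^0$ when it is a plane, and then $\mu$ is noncentral on that plane.
\end{proof}

This completes the proof of Theorem \ref{thm:B}, and shows that $\NN_\red$ has pure dimension $\lfloor rs/2\rfloor$.

\subsection{The open parts of the components}

Fix $w$ and a $w$-basis, and put
\[
x_i=z_i+\frac{w_i}{2},\qquad\text{so that}\qquad x_i+x_{i'}=w_i.
\]
The lattice
\[
\Lambda=\bigoplus_i p^{\lfloor x_i\rfloor}\co_Ee_i
\qquad\text{has dual}\qquad
\Lambda^\vee=\bigoplus_i p^{\lceil x_i\rceil}\co_Ee_i.
\]
For $i\ne *$ the number $2x_i$ is congruent modulo $2$ to the middle letter of $w$, while $2x_*$ has the other parity. Thus $\Lambda$
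is a vertex lattice of type $t(w)$. The group $\mathrm U(\bm V)$ is transitive on the vertex lattices of a given type, so they all
arise in this way. We write $\Lambda$ also for $\Lambda\otimes_{\co_E}W$.

\begin{definition}\label{def:open}
Let $\NN^\circ_{\Lambda,w}$ be the set of $L\in\NN(k)$ having a basis $(f_i)_{i\in I}$ such that
\[
L^\vee=\bigoplus p^{w_i}Wf_i,\qquad
\Lambda=\bigoplus p^{\lfloor x_i\rfloor}Wf_i,\qquad
\Lambda^\vee=\bigoplus p^{\lceil x_i\rceil}Wf_i.
\]
Let $\NN_{\Lambda,w}$ be its closure in $\NN_\red$.
\end{definition}

\begin{remark}
When $rs$ is even, the condition only says that the elementary divisors of $\Lambda$ with respect to $L$ are the
$p^{\lfloor x_i\rfloor}$. Indeed, $\Lambda$ and the chain $L^\vee\subset L$ always have a common adapted basis. Duality determines the
elementary divisors of $\Lambda$ with respect to $L^\vee$, and the two lists together determine the pairs
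$(\lfloor x_i\rfloor,w_i)$.
\end{remark}

For $a\in\frac12\Z_{\ge0}$ let
\[
\mathfrak K_a=\{g\in\End(N_0):\ord_p(g_{ij})\ge x_i-x_j+a\}.
\]
The formula $(g^\dagger)_{ij}=p^{w_i-w_j}\sigma(g_{j'i'})$ shows that $\mathfrak K_a$ is stable under $\dagger$. The group
$K=\mathfrak K_0^\times$ is the common stabilizer of $\Lambda$ and $\Lambda^\vee$. It is a $\theta$-stable parahoric subgroup, with
$\theta$-stable normal subgroups $K_a=1+\mathfrak K_a$ for $a>0$. By definition,
\[
\NN^\circ_{\Lambda,w}=Z(K,D).
\]

\begin{proposition}\label{prop:dimension}
The scheme $\NN^\circ_{\Lambda,w}$ is smooth of pure dimension $\lfloor rs/2\rfloor$.
\end{proposition}

\begin{proof}
As $D$ is $\tau$-stable, the part of $VD$ in $N_0$ is $D^\vee$. The set $\Sigma$ of Theorem \ref{thm:smooth} thus consists of the pairs $(i,j)$
with $w_i=1$, $w_j=0$ and $x_i\le x_j$. Equivalently,
\begin{equation}\label{eq:sigma}
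\Sigma=\{(i,j):w_i=1,\ w_j=0,\ z_i<z_j\}.
\end{equation}
Among the $rs$ pairs with $w_i=1$ and $w_j=0$, the involution exchanges those with $z_i<z_j$ and those with $z_i>z_j$. Equality $z_i=z_j$ occurs
for no pair if $rs$ is even, and for exactly one if $rs$ is odd.
\end{proof}

\subsection{The fibration}

Let $\mathfrak P=\mathfrak K_0\cap\End(D)$ and $\mathfrak P'=\mathfrak K_0\cap\End(D^\vee)$. Their unit groups are the stabilizer $P$ of $D$ in $K$, and
$\theta(P)$. In the notation of Lemma \ref{lem:lang}, set
\[
X_a=X(PK_a)\subset K/PK_a,\qquad a\in\tfrac12\Z_{>0}.
\]
Then $X_a=(\NN^\circ_{\Lambda,w})^\perf$ for large $a$. We study this tower one step at a time.

\begin{lemma}\label{lem:base}
The variety $Y_w$ is smooth, projective and irreducible of dimension $\frac12\sum b_cb_{c+1}$, and $X_{1/2}=Y_w^\perf$.
\end{lemma}

\begin{proof}
If the middle letter of $w$ is $0$, take $\Omega=\Lambda^\vee/p\Lambda$ with the form $\{\cdot,\cdot\}$. If it is $1$, take $\Omega=\Lambda/\Lambda^\vee$ with
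the form $p\{\cdot,\cdot\}$. Then $K/K_{1/2}$ is $\GL(\Omega_k)$, up to a factor $\GL_1$ which lies in the image of $P$ and may be ignored.

Let $G_c\subset\Omega_k$ be spanned by the vectors $p^{\lfloor x_i\rfloor}e_i$ with $i$ in the last $c$ runs. Thus $G_c^\perp=G_{\ell-c}$. Reading $w$
from the right, $x_i$ drops by one on leaving a run of ones, and is unchanged on leaving a run of zeros. So the image $\bar P$ of $P$ is the
stabilizer of those $G_c$ for which the $c$-th run consists of ones. The parabolic $\theta(\bar P)$ is the stabilizer of their orthogonals, which are the remaining
$G_c$.

It follows that $X_{1/2}$ is the perfection of the Deligne--Lusztig variety attached to $\bar P$ and the identity of the Weyl group, and that this variety is
$Y_w$. It is smooth, and it is closed in a partial flag variety. Its dimension is $\dim \bar P/(\bar P\cap\theta\bar P)$, which is the sum of $b_cb_{c+1}$ over the runs of
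ones. By symmetry this is half the full sum. The flags of $\bar P$ and $\theta(\bar P)$ share no proper nonzero subspace, so no proper $\theta$-stable parabolic contains
$\bar P$. Irreducibility follows from \cite{BR}.
\end{proof}

The quotient $\mathfrak k_a=K_a/K_{a+1/2}$ is a vector group. It is a sum of lines, one for each pair $(i,j)$ with $x_i-x_j+a\in\Z$. The map $\theta$ is a
$\sigma$-linear bijection of $\mathfrak k_a$, and so defines an $\F_p$-structure on it. Let $\mathfrak p_a\subset\mathfrak k_a$ be the image of $P\cap K_a$. It is the sum of
the lines with $x_i-x_j+a\ge0$.

\begin{lemma}\label{lem:step}
The map $X_{a+1/2}\to X_a$ is surjective, with fibers of constant dimension. Its fiber over $gPK_a$ is a torsor under the group
\[
A(\mathfrak q)=\{y\in\mathfrak k_a:\theta(y)-y\in\mathfrak q+\theta(\mathfrak q)\}/\mathfrak q,\qquad \mathfrak q=\Ad(g)\mathfrak p_a.
\]
\end{lemma}

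\begin{proof}
We first claim that $P\theta(P)\cap K_a$ has image $\mathfrak p_a+\theta(\mathfrak p_a)$ in $\mathfrak k_a$. Suppose that $b\in P$ and $b'\in\theta(P)$ satisfy
$bb'^{-1}\in K_a$, so that $b-b'\in\mathfrak K_a$. The lattices $\mathfrak P$, $\mathfrak P'$ and $\mathfrak K_a$ are all spanned by multiples of matrix units. Hence $b-b'=\beta-\beta'$
with $\beta\in\mathfrak P\cap\mathfrak K_a$ and $\beta'\in\mathfrak P'\cap\mathfrak K_a$. The element $v=b-\beta=b'-\beta'$ is a unit in both orders, and
\[
bb'^{-1}=(1+\beta v^{-1})(1+\beta'v^{-1})^{-1}.
\]
This proves the claim.

By Lemma \ref{lem:lang} and Lang's theorem for $K_a$, every point of $X_a$ has a representative $g\in K$ with $\theta(g)=gb$ and $b\in P$. This gives surjectivity. The points of
$K/PK_{a+1/2}$ above it are represented by $yg$ with $y\in\mathfrak k_a/\mathfrak q$, and
\[
(yg)^{-1}\theta(yg)=b\cdot\theta(g)^{-1}\,y^{-1}\theta(y)\,\theta(g).
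\]
By the claim, $yg$ defines a point of $X_{a+1/2}$ exactly when $\theta(y)-y$ lies in
\[
\Ad(\theta(g))\big(\mathfrak p_a+\theta(\mathfrak p_a)\big)=\mathfrak q+\theta(\mathfrak q).
\]
The dimension of this space does not depend on $g$.
\end{proof}

The subspace $\mathfrak q$ depends only on the image of $g$ in $Y_w$. The group $A(\mathfrak q)$ can be disconnected at special points of $Y_w$, but not at the generic point.

\begin{lemma}\label{lem:connected}
At the geometric generic point of $Y_w$ the group $A(\mathfrak q)$ is connected.
\end{lemma}

\begin{proof}
The map $y\mapsto\theta(y)-y$ is a Galois cover of $\mathfrak k_a$ with group $\mathfrak k_a^\theta$. A nonzero $\F_p$-rational linear form $\varphi$ on $\mathfrak k_a$ defines the quotient
cover $t^p-t=\varphi$, and this splits over a linear subspace only if $\varphi$ vanishes on it. It therefore suffices to show that a rational $\varphi$ vanishing on the generic
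$\mathfrak q$ is zero. As $Y_w$ is irreducible, such a $\varphi$ vanishes on $\mathfrak q$ at every point of $Y_w$.

Define $\omega$ by $\omega(e_i)=p^{-2z_i}e_{i'}$. It is an isometry of $\bm V$ lying in $K$, so both $1$ and $\omega$ define points of $Y_w$. Hence $\varphi$ vanishes on
$\mathfrak p_a+\Ad(\omega)\mathfrak p_a$. The map $\Ad(\omega)$ exchanges the lines $(i,j)$ and $(i',j')$, and
\[
(x_i-x_j)+(x_{i'}-x_{j'})=w_i-w_j\ge-1.
\]
Since $a\ge\frac12$, one of these two lines lies in $\mathfrak p_a$. Thus $\mathfrak p_a+\Ad(\omega)\mathfrak p_a=\mathfrak k_a$, and $\varphi=0$.
\end{proof}

\begin{proposition}\label{prop:fibration}
The scheme $\NN^\circ_{\Lambda,w}$ is irreducible, and has properties (2) and (3) of Theorem \ref{thm:A}.
\end{proposition}

\begin{proof}
We prove by induction on $a$ that $X_a$ is irreducible, and birational over $Y_w^\perf$ to the perfection of the product of $Y_w$ with an affine space. For $a=\frac12$ this is
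Lemma \ref{lem:base}.

The scheme $X_{a+1/2}$ has pure dimension by Lemma \ref{lem:lang}, so by Lemma \ref{lem:step} each of its components dominates $X_a$. Its generic fiber is a torsor under
$A(\mathfrak q)$ over the function field of $X_a$, which is perfect. By Lemma \ref{lem:connected}, this group is the perfection of a smooth connected unipotent group. Over a perfect
field such a group is split, so the torsor is trivial and is the perfection of an affine space. This completes the induction. Comparing dimensions gives (3).

The morphism $(\NN^\circ_{\Lambda,w})^\perf\to Y_w^\perf$ descends to a morphism $\NN^\circ_{\Lambda,w}\to Y_w$ after composition with a power of the $\F_{p^2}$-Frobenius of $Y_w$.
The result is a surjection of smooth varieties whose fibers all have dimension $e(w)$, and so it is flat.
\end{proof}

\subsection{The main result}

\begin{proof}[Proof of Theorem \ref{thm:A}]
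By Propositions \ref{prop:dimension} and \ref{prop:fibration}, each $\NN_{\Lambda,w}$ is an irreducible component having the three stated properties. For $\gamma\in\mathrm U(\bm V)$
we have $\gamma\NN_{\Lambda,w}=\NN_{\gamma\Lambda,w}$.

Conversely, any irreducible component is the closure of a connected component of some $Z(H_j,D)$, as in the proof of Proposition \ref{prop:partition}. Choose a $w$-basis of the
graded point $D$ as in Lemma \ref{lem:graded}, and form $\Lambda$ and $K$ from it. The group $H=U(W_\Q)\cap K$ is adapted to $D$, and we may enlarge $j$ so that $H\subset H_j$. All roots
in (\ref{eq:sigma}) belong to $U$. Hence
\[
Z(H,D)\subset Z(H_j,D)\cap\NN^\circ_{\Lambda,w}
\]
has dimension $\lfloor rs/2\rfloor$, and one connected component of $Z(H_j,D)$ is dense in $\NN_{\Lambda,w}$. By Lemma \ref{lem:lang} the others are its translates under
$H_j^\theta\subset\mathrm U(\bm V)$. So the given component is of the form $\NN_{\gamma\Lambda,w}$.

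Finally, suppose that $\NN_{\Lambda,w}=\NN_{\Lambda',w'}$. This is a bounded set of lattices preserved by the stabilizers of both $\Lambda$ and $\Lambda'$ in $\mathrm U(\bm V)$. Vertex
lattices correspond to the vertices of the building \cite[\S3]{Vol}, and distinct ones have distinct maximal compact stabilizers. Hence $\Lambda=\Lambda'$. The two dense open subsets
have a common point $L$. The relative position of the chains $L^\vee\subset L$ and $\Lambda^\vee\subset\Lambda$ determines the multiset of pairs $(x_i,w_i)$, hence that of the pairs
$(z_i,w_i)$. Together with the type of $\Lambda$ this determines $w$, and so $w=w'$.
\end{proof}

\subsection{Examples}

a) In signature $(n-1,1)$ the only word is $1^m01^m$, where $m=\lfloor(n-1)/2\rfloor$. Then $e(w)=0$, and $Y_w$ is the Deligne--Lusztig variety of \cite{VW}.

b) In signature $(2,2)$ the words are $1001$ and $0110$, with vertex lattices of types $0$ and $4$. For both $e(w)=0$, and $Y_w$ is the Fermat surface of degree $p+1$. These are the two
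families of components found in \cite{HP}.

c) In signature $(3,2)$ the words are $01110$ and $10101$. For the first, $e(w)=0$ and $Y_w$ is the Fermat threefold of degree $p+1$. For the second, $e(w)=1$. The plane $G_2$ is then
totally isotropic, and $G_1\subset G_2\cap\tau^{-1}G_2$. So $Y_w$ is, after perfection, birational to the surface of lines on the Fermat threefold. Compare \cite{FI,FHI}.

d) In signature $(3,3)$ the words are $01010$ and $10101$, with vertex lattices of types $1$ and $5$. After perfection, every component is birational to the product of the same surface
of lines with $\mathbb P^2$.

\section{Applications to Shimura varieties}\label{s:global}

Let $S$ be as in the introduction, with level $K^p$ away from $p$. A supersingular point of $S$ determines a Rapoport--Zink space $\mathscr M$, in which the quasi-isogenies respect the
polarizations up to a scalar. It is the disjoint union of the open and closed formal subschemes on which this scalar has a given valuation. Each of these, if nonempty, becomes a space
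$\NN$ of type (1) or (2) in Theorem \ref{thm:B} when one of its points is taken as the base point.

\begin{theorem}[{Rapoport--Zink \cite[Theorem 6.30]{RZ}}]
The scheme $S^{\mathrm{ss}}$ is a finite disjoint union of quotients $\Gamma\backslash\mathscr M_\red$, where each $\Gamma$ is a discrete group of self-quasi-isogenies. For $K^p$ sufficiently
small the quotient maps are \'etale.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The completed local rings of $S^{\mathrm{ss}}$ are those of $\mathscr M_\red$. By Theorem \ref{thm:B}, each point of $\mathscr M_\red$ is a smooth point of some irreducible component, and the
completion of that component is a formally smooth branch. The completed local ring is reduced, so if there is no other branch the point is smooth. The converse is clear.

In the unitary case the components of $\mathscr M_\red$ are quasi-compact, and by Theorem \ref{thm:A} they form finitely many orbits under the group of self-quasi-isogenies. As in
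\cite[\S6]{Vol}, once $K^p$ is small enough no nontrivial element of $\Gamma$ carries a component to one that meets it. Each component then maps isomorphically onto an irreducible
component of $S^{\mathrm{ss}}$.
\end{proof}

\end{document}
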